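\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\RR}{\mathbf R}
\renewcommand{\AA}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHs}{\mathrm{SH}^{S^1}}
\newcommand{\KGL}{\mathit{KGL}}
\newcommand{\Mod}{\text{-}\mathrm{Mod}}
\newcommand{\Ztr}{\ZZ_{\mathrm{tr}}}
\newcommand{\nis}{\mathrm{Nis}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
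\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\title[Mixed motives at the residue characteristic]{Mixed motives over regular schemes at the residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a regular scheme of finite type over $\ZZ$, of dimension $N$. We show that the category of motives built from Nisnevich sheaves with transfers over $X$ is equivalent to the category of modules over Spitzweck's motivic cohomology spectrum, once the primes smaller than $N$ are inverted. The other residue characteristics are not inverted, and the fibres of $X$ may be singular or non-reduced. Over $\ZZ_{(p)}$, the equivalence is integral in dimension at most $p$. The localization property and Voevodsky's base change conjecture follow for these schemes and coefficients. The proof compares relative cycles with algebraic $K$-theory by means of Adams operations and moving lemmas.
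\end{abstract}

\maketitle

\tableofcontents

Two categories of Nisnevich motives can be attached to a scheme $X$ and a commutative ring $R$. The first, $\DM(X,R)$, is built from the relative cycles of Suslin and Voevodsky \cite{CD1}. The second consists of the modules over Spitzweck's spectrum $MR_X$ \cite{Sp}, whose integral form is the zeroth slice of the motivic sphere \cite{BEM}. Modules inherit the six operations from stable homotopy theory. For $\DM$, even the localization triangle is a serious problem, and one approaches it by comparing the two categories.

R\"ondigs and {\O}stv{\ae}r made this comparison over fields of characteristic zero \cite{RO}. Hoyois, Kelly and {\O}stv{\ae}r made it over perfect fields of characteristic $p$, with $p$ inverted \cite{HKO}. Still with $p$ inverted, Cisinski and D\'eglise extended it to all regular schemes over a field, and to singular ones using the cdh topology \cite[Theorems 3.1 and 5.1]{CD2}. Recently Zhang proved the Nisnevich statement for every noetherian scheme of finite dimension whose positive residue characteristics are invertible in $R$ \cite{Zh}. None of these results gives $p$-primary information at a point of characteristic $p$. For a scheme which surjects onto $\Spec\ZZ$, they apply only with rational coefficients.

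\medskip

This article treats the $p$-primary part for regular schemes, including ramified ones. If $X$ is regular, of finite type over $\ZZ$ and of dimension $N\geq1$, we obtain a symmetric monoidal equivalence
$$MR_X\Mod\simeq\DM(X,R)\qquad\text{as soon as $(N-1)!$ is invertible in $R$.}$$
The general statement is Theorem \ref{thm:main}. It has no finite type hypothesis, and it contains \cite[Theorem 3.1]{CD2} with no restriction on $R$. At a point $x$ of characteristic $p$, it suffices that $\cO_{X,x}$ contain a field, or be unramified, or satisfy
$$\dim\cO_{X,x}+\dim_{\kappa(x)}\Omega^1_{\kappa(x)/\FF_p}\leq p\,.$$
The last case is the point of the paper. A ramified regular ring is not a limit of smooth algebras over $\ZZ$ or over a field, and Gersten's conjecture can fail for it \cite{Fe}. One would like the integral comparison for all regular schemes. We do not reach it: see Remark \ref{rem:limit}. Singular schemes and cdh-motives are not considered here.

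\medskip

The proof restricts sheaves of cycles to a point of $X$. A form of Voevodsky's cancellation theorem \cite{V3} survives this restriction. An induction on the weight, in the spirit of \cite{V2} and \cite{Su2}, then reduces the problem to showing that the restricted sheaves are built from Tate suspensions. This is easy in weights larger than the degree of imperfection of the residue field. In the remaining weights we extract cycles from $K$-theory with quasi-finite supports, a construction of Friedlander and Suslin \cite{FS}. Regularity enters through Quillen's d\'evissage and the description of $K$-theory by vector bundles. The weights are separated by Adams operations, as in Thomason's proof of absolute purity for large primes \cite{Th}.

Three moving arguments are needed. The first is a variant of Suslin's equidimensionality theorem \cite{Su1}. The second bounds the weights of $K$-theory by general position, and is modelled on Soul\'e's bound for the $\gamma$-filtration \cite{So}. The third adapts the subdivision method of Bloch \cite{Bl} and Levine \cite{Le1}, with blow-ups of faces replaced by a tropical argument close to \cite{Te}.

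\section*{Conventions}

Schemes are noetherian of finite dimension, and $R$ is a commutative ring. For a field $k$ of characteristic $p>0$, we put $r(k)=\dim_k\Omega^1_{k/\FF_p}$.

We work with stable $\infty$-categories. We write $\SHs(S)$ for the category of $\AA^1$-invariant Nisnevich sheaves of spectra on smooth $S$-schemes, and $\Omega^\infty:\SH(S)\to\SHs(S)$ for the usual functor. Colimits in $\SHs(S)$ are computed sectionwise. A presheaf of spectra or of abelian groups on smooth (or smooth affine) $S$-schemes defines an object of $\SHs(S)$: one sheafifies, and then applies $P\mapsto|P(-\times\Delta^\bullet)|$. Presheaves are extended by colimits to projective limits of smooth schemes with affine transition maps.

Let $T=\AA^1/\Gm$. An object of $\SHs(S)$ is \emph{$j$-effective} if it lies in the localizing subcategory generated by the $T^j\wedge V_+$, with $V$ smooth over $S$.

\section{Motives and modules}

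\begin{num}\label{num:recall}
Let $\varphi_*:\DM(X,R)\to\SH(X)$ be the functor which forgets transfers. Voevodsky's Eilenberg--MacLane spectrum is $HR_X=\varphi_*(R_X)$, and there is an adjunction
$$t^*:HR_X\Mod\rightleftarrows\DM(X,R):t_*$$
with $t^*$ symmetric monoidal \cite[\S2]{CD2}. A morphism $f:X\to Y$ induces a map $\tau_f:f^*HR_Y\to HR_X$.

Write $F_n$, or $F_{n,X}$, for the sheaf $\Ztr(\Gm^{\wedge n})$ on smooth $X$-schemes. In $\SHs(X)$ we have $F_n[n]\simeq\Ztr(\AA^n)/\Ztr(\AA^n-0)$. Moreover,
\begin{equation}\label{eq:tower}
H\ZZ_X\simeq\varinjlim_n\Gm^{\wedge-n}\wedge\Sigma^\infty F_{n,X}\,,\qquad HR_X\simeq H\ZZ_X\otimes R\,,
\end{equation}
compatibly with the base change maps \cite[\S2.2]{Zh}.

Using Hoyois's description of $M\ZZ$ \cite[Theorem 21]{Ho}, Zhang constructs a map of commutative algebras $\mu:MR_X\to HR_X$, compatible with pullback and with extension of coefficients \cite[\S2.3]{Zh}. It is invertible when all positive residue characteristics of $X$ are invertible in $R$ \cite[Theorem 1.1]{Zh}.
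\end{num}

\begin{prop}\label{prop:modules}
For any $X$, the functor $t^*$ is an equivalence.
\end{prop}

\begin{proof}
The functor $t_*$ is conservative and preserves colimits. It is thus enough to show that the unit $M\to t_*t^*M$ is invertible on generators.

Locally, a smooth $X$-scheme $V$ is a closed subscheme with trivial normal bundle of an open subscheme $U\subset\PP^N_X$. Then $T^c\wedge V_+\simeq U/(U-V)$, where $c$ is the codimension. So the Tate twists of the modules $HR_X\wedge U_+$, for $j:U\to\PP^N_X$ an open immersion, are generators.

Let $q:\PP^N_X\to X$ be the projection, and $\mathit{Th}$ the Thom object of its tangent bundle. The purity map $q_\sharp\to q_*(\mathit{Th}\otimes-)$ is invertible for modules, and also in $\DM$ \cite[11.4.5]{CD1}. Hence $t^*$ commutes with $q_*$, as does $t_*$, and
$$HR_X\wedge U_+\simeq q_*(\mathit{Th}\otimes j_\sharp HR_U)\,.$$
Both $t^*$ and $t_*$ commute with tensoring by invertible objects, and with $j_\sharp$; for $t_*$ and $j_\sharp$, this is \cite[6.3.11]{CD1}. We are reduced to the module $HR_U$ over $U$, for which the unit is invertible by definition.
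\end{proof}

\begin{lm}\label{lm:regular}
If $f:X\to Y$ is a regular morphism between regular schemes, then $f^*F_{n,Y}\simeq F_{n,X}$ for all $n$, and $\tau_f$ is invertible.
\end{lm}

\begin{proof}
We may assume $X$ and $Y$ affine. By Popescu's theorem, $X$ is a limit of smooth affine $Y$-schemes. We must show that $\varinjlim F_n(U_\alpha)\to F_n(U)$ is bijective when $U=\varprojlim U_\alpha$ and all these schemes are regular and affine.

Suppose that a relative cycle over $U_\alpha$ vanishes over $U$. Then it vanishes over the schematic image of $U$ in $U_\alpha$, through which $U_\beta$ factors for large $\beta$. This gives injectivity.

Let $Z\subset\Gm^n\times U$ be integral, and finite and surjective over a component of $U$. The characteristic polynomials of the coordinates define a subscheme $Z'\supset Z$ of $\Gm^n\times U$ which is finite and flat over $U$. As $U$ is regular, a high syzygy of $\cO_Z$ over $\cO_{Z'}$ is flat over $U$. So $[Z]$ is a combination of cycles of coherent sheaves finite and flat over $U$. These sheaves descend to some $U_\alpha$, and their cycles commute with base change. This gives surjectivity.
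\end{proof}

\begin{num}\label{num:fields}
We use the following facts over a prime field \cite{Le2,BE}. The unit identifies $H\ZZ$ with the zeroth slice of the sphere. The slice filtration $f_j\KGL$ has graded pieces $T^j\wedge H\ZZ$. The functor $\Omega^\infty$ sends $j$-effective spectra to $j$-effective objects.

Over an arbitrary field, we define $f_j\KGL$ by pullback from the prime field. This pullback commutes with $\Omega^\infty$. With Lemma \ref{lm:regular}, we see that over every field $\mu$ is invertible, and that $F_j=\ZZ(j)[j]$ and $\Omega^\infty f_j\KGL$ are $j$-effective.
\end{num}

\section{Comparison theorem: statement and consequences}

\begin{df}
A regular local ring $A$ with residue field $k$ of characteristic $p>0$ is \emph{small} if
$$\dim A+r(k)\leq p\,.$$
A regular scheme $X$ is \emph{$R$-admissible} if the following holds for each point $x$ whose residue characteristic is a prime not invertible in $R$: there is a local homomorphism $A\to\cO_{X,x}$ which is a regular morphism, with $A$ small.
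\end{df}

The rings $\FF_p$ and $\ZZ_{(p)}$ are small. Hence regular schemes over a field, and unramified regular schemes, are $R$-admissible for all $R$. A smooth scheme over an $R$-admissible scheme is $R$-admissible.

\begin{thm}\label{thm:main}
Let $X$ be an $R$-admissible regular scheme. Then $\mu:MR_X\to HR_X$ is invertible, and it induces an equivalence of symmetric monoidal categories
$$MR_X\Mod\simeq\DM(X,R)\,.$$
\end{thm}

\begin{cor}
Let $X$ be a regular scheme of dimension $N$, of finite type over a Dedekind domain whose residue fields at maximal ideals are perfect. Assume that each prime $p<N$ is invertible either in $R$ or on $X$. Then $X$ is $R$-admissible, so that $MR_X\Mod\simeq\DM(X,R)$.
\end{cor}

\begin{proof}
We may assume that the Dedekind domain has characteristic zero. A point $x$ of characteristic $p$ then lies over a maximal ideal, so $r(\kappa(x))=\dim\overline{\{x\}}$. Hence $\dim\cO_{X,x}+r(\kappa(x))\leq N$, and $\cO_{X,x}$ is small if $p\geq N$.
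\end{proof}

\begin{cor}
Over the category of $R$-admissible regular schemes:
\begin{enumerate}
\item the map $\tau_f:f^*HR_Y\to HR_X$ is invertible for every $f:X\to Y$, as conjectured by Voevodsky \cite[Conjecture 17]{V1};
\item $\DM(-,R)$ has the localization property for every closed immersion.
\end{enumerate}
\end{cor}

\begin{proof}
The spectra $MR_X$ are stable under pullback, which gives (1). Their modules inherit localization from $\SH$. The equivalence of Theorem \ref{thm:main} commutes with pullbacks, hence with their adjoints, which gives (2).
\end{proof}

Theorem \ref{thm:main} follows from an unstable local statement, which will be proved in Section \ref{sec:proof}.

\begin{thm}\label{thm:local}
Let $S$ be the spectrum of a small henselian regular local ring, and $s:\Spec k\to S$ its closed point, of characteristic $p$. For all $n\geq0$, the map $s^*F_{n,S}\to F_{n,k}$ of $\SHs(k)$ becomes invertible after localization at $p$.
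\end{thm}

\begin{proof}[Proof that Theorem \ref{thm:local} implies Theorem \ref{thm:main}]
Let $C$ be the cone of $\mu:M\ZZ_X\to H\ZZ_X$. By Proposition \ref{prop:modules}, we have to show that $C\otimes R=0$. This can be checked after pullback to each point $x$ of $X$ \cite[Proposition B.3]{BH}.

Let $p$ be the characteristic exponent of $\kappa(x)$. Zhang's theorem over $\cO_{X,x}$ gives $x^*C[1/p]=0$. This suffices if $p$ is invertible in $R$. Otherwise, we must show that $x^*C_{(p)}=0$. By Lemma \ref{lm:regular}, we may replace $X$ by the spectrum of a small ring, and then by its henselization. Theorem \ref{thm:local} and \eqref{eq:tower} now identify $x^*\mu$, localized at $p$, with the map $\mu$ of the residue field. The latter is invertible by \ref{num:fields}.
\end{proof}

\section{Restriction to the closed point}

From now on, $S$ is a henselian regular local scheme of dimension $d$. Its closed point is $s:\Spec k\to S$, where $k$ has characteristic $p>0$ and $r=r(k)$ is finite. Its generic point is $\eta$.

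\subsection*{The henselian singular complex}

\begin{num}
For an affine $S$-scheme $Y$, let $Y_0$ be its special fibre and $Y^h$ its henselization along $Y_0$. For a presheaf of spectra $P$, put
$$C^hP(Y)=\big|P\big((Y\times\Delta^\bullet)^h\big)\big|\,.$$
The use of henselizations to compute $s^*$ goes back to \cite{DKO}.

Two standard properties of henselian pairs will be used. First, maps to a smooth affine scheme extend from the closed subscheme of a henselian pair \cite{El}. Second, let $Z$ be an affine $Y^h$-scheme of finite type with $Z_0$ finite over $Y_0$. By Zariski's main theorem and lifting of idempotents, $Z$ is the disjoint union of a finite $Y^h$-scheme, its \emph{finite part}, and of a scheme with empty special fibre.

A \emph{generic local scheme} is the henselization $S'$ of a smooth $S$-scheme at a generic point of its special fibre. It is regular of dimension $d$. The residue fields $k'$ of these schemes are the function fields of the smooth connected $k$-schemes. An object of $\SHs(k)$ which vanishes on all these fields is zero \cite{Mo}.
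\end{num}

\begin{num}\label{num:transfers}
We say that a presheaf \emph{has transfers} if it extends to Voevodsky's category of framed correspondences, takes finite sums to products, and inverts the suspension correspondences \cite{GP}. This holds for $F_n$, and for $\Omega^\infty E$ with $E$ in $\SH(S)$; see \cite{EHKSY} and \cite[Theorem 18]{Ho}.

Let $h$ be an $\AA^1$-invariant presheaf of abelian groups with transfers on smooth $k$-schemes. Then:
\begin{itemize}
\item[(i)] the presheaves $H^i_\nis(-,h_\nis)$ are $\AA^1$-invariant;
\item[(ii)] $\mathbf R\Gamma_\nis(\Gm\times k',h_\nis)=h(\Gm\times k')$ for each function field $k'$.
\end{itemize}
For (ii), see \cite{GP,DP,DK}. Statement (i), over a field which need not be perfect, is the main theorem of Druzhinin \cite{Dr}.

The same holds if $h$ is defined only on affine schemes. Indeed, $V\mapsto\varprojlim_{Y\to V}h(Y)$, with $Y$ smooth and affine, is an $\AA^1$-invariant extension of $h$. It has transfers, because a framed correspondence with affine source factors through an affine \'etale neighbourhood of its support.
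\end{num}

\begin{prop}\label{prop:compute}
Let $P$ be a presheaf of spectra on smooth affine $S$-schemes.
\begin{enumerate}
\item A map $P\to P'$ which is inverted by $C^h$ is inverted by $s^*$.
\item If $P$ has transfers, the natural map $C^hP(Y)\to(s^*P)(Y_0)$ is invertible for $Y=S'$ and $Y=S'\times\Gm$, where $S'$ is any generic local scheme.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P_0$ be the left Kan extension of $P$ along $Y\mapsto Y_0$, and put $P_1=|P_0(-\times\Delta^\bullet)|$. Then $s^*P$ is the object of $\SHs(k)$ defined by $P_1$. We claim that $C^hP(Y)\to P_1(Y_0)$ is invertible. Both sides commute with colimits in $P$, so we may take $P=\Sigma^\infty V_+$ with $V$ smooth and affine. The map
$$V\big((Y\times\Delta^\bullet)^h\big)\to V(Y_0\times\Delta^\bullet)$$
is a trivial Kan fibration, because $(Y\times\Delta^b)^h$ is henselian along the union of its boundary and its special fibre. This proves the claim. As every smooth affine $k$-scheme is of the form $Y_0$ \cite{El}, we get (1).

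For (2), we give transfers to $\pi_iP_1$. Consider a framed correspondence from $Y_0$ to $Y'_0$. It consists of an affine \'etale $\AA^N_{Y_0}$-scheme $U_0$, functions $\phi_1,\dots,\phi_N$ on $U_0$ cutting out the support, and a map $U_0\to Y'_0$. Lift $U_0$ to an affine \'etale $\AA^N_Y$-scheme $U$, and lift the functions. After replacing $U$ by an \'etale neighbourhood of $U_0$, lift the map to $Y'$. Over $Y^h$, the finite part of $\{\phi=0\}$ is a closed subscheme of $\AA^N$, by Nakayama's lemma. It is the support of a framed correspondence from $Y^h$ to $Y'$.

A finite scheme over a henselian pair is henselian. So this correspondence induces a map $C^hP(Y')\to C^hP(Y)$. The same construction over $(Y\times\AA^1)^h$, with values prescribed at $0$ and $1$, shows that two lifts are homotopic. The induced map on homotopy groups is therefore independent of the lift, and compatible with composition.

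By \ref{num:transfers}(i) and the descent spectral sequence, the Nisnevich sheafification of $P_1$ is $\AA^1$-invariant. It is thus $s^*P$, and (2) follows from \ref{num:transfers}(ii).
\end{proof}

\subsection*{Cancellation}

\begin{prop}\label{prop:cancel}
For $n\geq0$, the map $s^*F_n\to\Omega_{\Gm}s^*F_{n+1}$ is invertible.
\end{prop}

\begin{proof}
Put $h_n(Y)=\pi_*C^hF_n(Y)$, and let $h_{n+1}(Y\wedge\Gm)$ be the reduced summand of $h_{n+1}(Y\times\Gm)$. By Proposition \ref{prop:compute}, it is enough to show that the suspension map $u:h_n(Y)\to h_{n+1}(Y\wedge\Gm)$ is bijective. We follow Voevodsky \cite[\S4]{V3}. The only change is that we pass to finite parts.

Let $\gamma$ be a finite correspondence to $\Gm^n\times\Gm$, defined on an affine \'etale neighbourhood of $Y_0\times\Gm$ in $Y\times\Gm$. Let $a$ be the coordinate of $\Gm$ in the source, and $b$ the last coordinate in the target. Let $f$ be a polynomial in $a,b$ whose zero locus on the special fibre of the support of $\gamma$ is finite over $Y_0$. Take the finite part of $\gamma\cdot\operatorname{div}(f)$ over $Y^h$, and push it to $Y^h\times\Gm^n$. This is a finite correspondence $[\gamma;f]$, whose formation commutes with pullback in $Y$.

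On the special fibre of the support, $b$ and $b^{-1}$ are integral over $\cO(Y_0)[a^{\pm1}]$. Hence
$$\rho_N(\gamma)=[\gamma;a^N-1]-[\gamma;a^N-b]$$
is defined for large $N$. For the same reason, if $M$ and $N$ are large, the polynomial
$$\lambda(a^N-1)(a^M-b)+(1-\lambda)(a^M-1)(a^N-b)$$
satisfies the finiteness condition over $Y_0\times\AA^1$, and gives a homotopy between $\rho_N(\gamma)$ and $\rho_M(\gamma)$. Applying this over the schemes $Y\times\Delta^i$, we get a well defined map $\rho:h_{n+1}(Y\wedge\Gm)\to h_n(Y)$.

The divisors of $a^N-1$ and $a^N-a$ on $\Gm$ have degrees $N$ and $N-1$. So $\rho u=1$. Now let $\gamma\in h_{n+1}(Y\wedge\Gm)$. Let $\epsilon$ be the automorphism of $h_{n+2}(Y\wedge\Gm\wedge\Gm)$ which exchanges the last two factors in both source and target. The exchange on $\Gm^{\wedge2}$ is homotopic to $-1$ through finite correspondences defined over $\ZZ$ (\emph{loc.\ cit.}), so $\epsilon=1$. By construction, $\rho\epsilon u(\gamma)=u\rho(\gamma)$. Hence $\gamma=u\rho(\gamma)$.
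\end{proof}

\begin{df}
A presheaf $P$ over $S$ is \emph{negligible} if $s^*P$ is $1$-effective.
\end{df}

\begin{cor}\label{cor:criterion}
If $F_n\otimes\ZZ_{(p)}$ is negligible for all $n\geq1$, then the conclusion of Theorem \ref{thm:local} holds for $S$.
\end{cor}

\begin{proof}
Let $C_n$ be the cone of $s^*F_{n,S}\to F_{n,k}$, localized at $p$. We have $C_0=0$. Proposition \ref{prop:cancel}, applied to $S$ and to $\Spec k$, gives $\Omega_{\Gm}C_{n+1}\simeq C_n$. If $C_n=0$, every map from a $1$-effective object to $C_{n+1}$ is therefore zero. But $C_{n+1}$ is $1$-effective, by hypothesis and \ref{num:fields}. So $C_{n+1}=0$.
\end{proof}

\subsection*{Quasi-finite supports}

\begin{lm}\label{lm:codim}
Let $V$ be a smooth $k$-scheme and $Z\subset V$ a closed subset of codimension $>r$. Then $V/(V-Z)$ is $1$-effective.
\end{lm}

\begin{proof}
By noetherian induction on $Z$ and excision, we may shrink $V$ around a generic point $z$ of $Z$. We have
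$$\dim\Omega^1_{\kappa(z)/k}\leq r(\kappa(z))=r+\dim Z<\dim V\,.$$
So some function vanishing on $Z$ has nonzero differential at $z$. We may thus assume that $Z$ lies in a smooth principal divisor $D$. Then $V/(V-Z)$ is the cone of $(V-Z)/(V-D)\to V/(V-D)$. By homotopy purity, these two objects are $T\wedge(D-Z)_+$ and $T\wedge D_+$.
\end{proof}

\begin{num}
Fix $m\geq1$. For $Y$ smooth and affine over $S$, put $A_Y=(\AA^m\times Y)^h$. A closed subset $Z\subset A_Y$ is \emph{thin} if $Z_0$ is quasi-finite over $Y_0$. For $E$ in $\SHs(S)$, put
$$Q_mE(Y)=\varinjlim_{Z\text{ thin}}E_Z(A_Y)\,,\qquad\Phi_mE(Y)=\varinjlim_{Z\text{ thin}}E(A_Y-Z)\,,$$
where $E_Z$ denotes sections with support in $Z$. These functors preserve colimits in $E$. For $V\subset\AA^m_S$ open, we also put
$$E^\fin(V)(Y)=\varinjlim_ZE_Z(V\times Y)\,,$$
where $Z$ runs over the closed subsets of $V\times Y$ which are finite over $Y$.
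\end{num}

\begin{prop}\label{prop:supports}
Let $E$ be an object of $\SHs(S)$.
\begin{enumerate}
\item There is a natural cofibre sequence $s^*Q_mE\to s^*E\to s^*\Phi_mE$.
\item There is a natural isomorphism $s^*Q_mE\simeq s^*\big(E^\fin(\AA^m)/E^\fin(\AA^m-0)\big)$.
\item If $m>r$, then $Q_mE$ is negligible.
\item If $E$ has transfers, so does $\Phi_mE$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The map $E(Y)\to E(A_Y)$ is inverted by $C^h$, as $C^hE$ is $\AA^1$-invariant. Apply Proposition \ref{prop:compute}(1).

(2) Define $Q'$ like $Q_mE$, using only the thin subsets which miss the zero section. Pullback along $(\lambda,t)\mapsto\lambda t$ is an $\AA^1$-homotopy between the zero map and the identity of $Q'$. So $s^*Q'=0$. Consider the map
$$E^\fin(\AA^m)/E^\fin(\AA^m-0)\to Q_mE/Q'\,.$$
Let $Y$ be the henselization of a smooth $S$-scheme at a point above $s$. Over $Y$, a thin support in an \'etale neighbourhood of $\AA^m_{Y_0}$ splits into two parts. One misses the zero section. The other is empty, or is finite and local, centred at the origin of the closed fibre; it maps isomorphically onto its image in $\AA^m_Y$. By Nisnevich excision, both stalks at $Y$ are thus $\varinjlim E_Z(\AA^m_Y)$, where $Z$ is finite and centred at the origin. So the sheafified cone of our map is extended by zero from $S-s$, and $s^*$ kills it.

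(3) Let $B=E^\fin(\AA^m)/E^\fin(\AA^m-0)$. We may replace $B$ by $\AA^m_+\wedge B$. Translating supports by $v$ identifies the latter with the presheaf
$$Y\mapsto\bigoplus_{v\in\AA^m(Y)}\operatorname{cone}\Big(\varinjlim_{Z\cap v(Y)=\emptyset}E_Z(\AA^m_Y)\to\varinjlim_ZE_Z(\AA^m_Y)\Big)\,.$$
Consider the category of pairs $(Y,Z)$ with $Z\subset\AA^m_Y$ closed and finite over $Y$, a morphism $(Y',Z')\to(Y,Z)$ being a map $f:Y'\to Y$ with $f^{-1}Z\subset Z'$. The formula above makes sense for any presheaf of spectra on this category in place of $E_Z(\AA^m_Y)$, and it preserves colimits. It sends the presheaf represented by $(Y,Z)$ to $\AA^m_Y/(\AA^m_Y-Z)$. This is negligible by Lemma \ref{lm:codim}.

(4) Let $\Gamma$ be the support of a framed correspondence from $Y$ to $Y'$. As $\Gamma$ is finite over $Y$, the scheme $A_Y\times_Y\Gamma$ is henselian along its special fibre, so it maps to $A_{Y'}$. Given a thin subset $Z'\subset A_{Y'}$, pull it back to $A_Y\times_Y\Gamma$ and take its image $Z$ in $A_Y$. Then $Z$ is thin, and we get a framed correspondence from $A_Y-Z$ to $A_{Y'}-Z'$. This construction respects composition, sums and suspension.
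\end{proof}

\begin{ex}\label{ex:cycles}
Let $\sigma$ be a point of $S$, and $E=\sigma_*\ZZ(j)[2j]$. If $Z\subset\AA^m_Y$ is finite over $Y$, its fibre $Z_\sigma$ has codimension $\geq m$ in a smooth $\kappa(\sigma)$-scheme. For $j<m$, motivic cohomology of weight $j$ with support in $Z_\sigma$ vanishes. So
$$s^*Q_m\big(\sigma_*\ZZ(j)[2j]\big)=0\qquad(j<m)\,.$$
For $j=m$, it is the group of cycles of codimension $m$ supported on $Z_\sigma$, placed in degree $2m$, compatibly with pullback. If $\sigma=\eta$, this gives $E^\fin(V)=\Ztr(V)$, because $Y$ is regular. So
$$s^*Q_m\big(\eta_*\ZZ(m)[2m]\big)\simeq s^*F_m[m]\,.$$
In particular, $F_m$ is negligible for $m>r$.
\end{ex}

\section{Moving lemmas}

In this section $k$ is infinite. We fix $m\geq1$ and a generic local scheme $S'$, with residue field $k'$. Affine spaces, simplices and cubes are taken over $S'$.

\subsection*{Equidimensionality}

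\begin{num}
Put $A^b=(\AA^m\times\Delta^b)^h$. A closed subset $Z\subset A^b$ is \emph{in good position} if $Z_0$ meets $(\AA^m\times F)_0$ in codimension $\geq m$ for each face $F$ of $\Delta^b$, including $\Delta^b$ itself. Thin subsets are in good position. For a presheaf $P$ of spaces or of spectra, put
$$\Phi(P)=\Big|\varinjlim_{Z\text{ thin}}P(A^\bullet-Z)\Big|\,,\qquad\Psi(P)=\Big|\varinjlim_{Z\text{ in good position}}P(A^\bullet-Z)\Big|\,.$$
If $E$ is an object of $\SHs(S)$ with transfers, Propositions \ref{prop:compute} and \ref{prop:supports}(4) give
\begin{equation}\label{eq:stalk}
\Phi(E)\simeq(s^*\Phi_mE)(k')\,.
\end{equation}

The functors $\Phi$ and $\Psi$ depend only on the values of $P$ on quasi-affine schemes. They preserve colimits and finite products. They send $\AA^1$ to a simplicial ring in which $1$ is homotopic to $0$, hence to a contractible space. So they invert the $\AA^1$-equivalences of presheaves, that is, the maps inverted by $P\mapsto|P(-\times\Delta^\bullet)|$.
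\end{num}

\begin{lm}\label{lm:suslin}
The map $\Phi(P)\to\Psi(P)$ is an equivalence.
\end{lm}

\begin{proof}
Consider the category of pairs $(B,Z)$, where $B=(\AA^N)^h$ for some $N$, and $Z\subset B$ is closed with $Z_0$ of codimension $\geq m$ in $B_0$. A morphism $(B',Z')\to(B,Z)$ is an $S'$-morphism $f:B'\to B$ with $f^{-1}Z\subset Z'$. Both functors are defined on all presheaves on this category, and preserve colimits. We may therefore evaluate them on the presheaf represented by $(B,Z)$. We obtain the simplicial sets of maps $f:A^b\to\AA^N$ such that $f^{-1}Z$ is thin, respectively in good position. We show that both are contractible Kan complexes.

Suppose given compatible maps of the required kind on the facets of $A^b$. As $A^b$ is affine and flat over $\Delta^b$, they extend to some $f:A^b\to\AA^N$. Let $t_0,\dots,t_b$ be the barycentric coordinates. For a polynomial map $g:\AA^m\to\AA^N$ of degree $\leq b$, put $f_g=f+t_0\cdots t_b\,g$. This map has the same boundary values as $f$. It is enough to find $g$ such that $(f_g^{-1}Z)_0$ is quasi-finite over $\{t_0\cdots t_b\neq0\}$.

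This condition concerns only special fibres. Let $G$ be the affine space of the maps $g$ over $k'$. Consider the tuples $(g,x,w_0,\dots,w_b)$, where $x$ lies in the interior of $\Delta^b$, the $w_i\in\AA^m$ are distinct, and $f_g(w_i,x)\in Z_0$ for all $i$. The values of $g$ at $b+1$ distinct points can be prescribed freely. So these tuples form a scheme of dimension $\leq\dim G+b$. If $g$ does not satisfy our condition, the fibre of this scheme over $g$ has dimension $\geq b+1$. Hence a general $g\in G(k')$ satisfies it, and we lift $g$ to $S'$.
\end{proof}

\subsection*{An upper bound for the weights of $K$-theory}

\begin{num}
Let $K=\Omega^\infty\KGL$. On regular schemes, this is Quillen's $K$-theory. Let $\tilde K$ be the fibre of the rank map $K\to\ZZ$; it is the truncation $\tau_{\geq1}K$ in Nisnevich sheaves.

Fix a positive integer $\ell$ which generates $(\ZZ/p)^\times$. The Adams operation $\psi^\ell$ comes from an endomorphism $\psi$ of $\KGL_{(p)}$, defined over $\Spec\ZZ$ \cite{Ri,BEM}. It acts on $K_{(p)}$ and on $\tilde K_{(p)}$.
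\end{num}

\begin{prop}\label{prop:upper}
The operator $\theta=\prod_{j=1}^{m-1}(\psi-\ell^j)$ annihilates $\pi_*\Phi(\tilde K_{(p)})$.
\end{prop}

\begin{proof}
By Lemma \ref{lm:suslin}, we may replace $\Phi$ by $\Psi$. Let $\Gr_e$ be the Grassmannian of rank $e$ quotients of $\cO^\infty$, and $\Gr=\varinjlim\Gr_e$. We first check that
\begin{equation}\label{eq:grass}
\Psi(\Gr)\simeq\Omega^\infty\Psi(\tilde K)\,,
\end{equation}
where $\Omega^\infty$ here denotes the underlying space of a spectrum. The arguments are classical (compare \cite{Gr,MV}), but our schemes are only quasi-affine.

On such a scheme, a vector bundle $\mathcal V$ admits a surjection $v:\cO^M\to\mathcal V$. The homotopy $u\mapsto((1-\lambda)u,\lambda v)$ contracts the presheaf of surjections $\cO^N\to\mathcal V$ inside that of surjections $\cO^{N+M}\to\mathcal V$. Hence $\Gr_e\to\Vect_e$ is an $\AA^1$-equivalence of presheaves on quasi-affine schemes.

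Next, the Rees construction deforms a filtered bundle to its associated graded bundle. Applied in each degree of Waldhausen's $S_\bullet$-construction, it shows that $\Psi(K)$ is the group completion of $\Psi(\Vect)$. It also shows that each element of $\pi_0\Psi(\Vect)$ is a summand of a trivial bundle. Finally, the cyclic permutation of $\cO^3$ is $\AA^1$-homotopic to the identity. So the group completion is the telescope of $-\oplus\cO$. This proves \eqref{eq:grass}.

A class in $\pi_a\Psi(\tilde K)$ is thus represented by a map from a finite simplicial set to the simplicial set defining $\Psi(G)$, where $G$ is the Grassmannian of rank $e$ quotients of $\cO^N$. This involves finitely many maps $f_i:A^{b_i}-Z_i\to G$.

Let $\mathcal U$ be the tautological bundle, and $D\subset G$ the union of the Schubert varieties of codimension $\geq m$. The group $K_0(G_\ZZ)$ is free on the Schubert classes, and $\psi^\ell$ acts by $\ell^j$ on the $j$-th graded piece of the filtration by codimension. Hence $\theta([\mathcal U]-e)$ vanishes on $G-D$. By homogeneity, it vanishes on $G-gD$ for each $g\in\mathrm{GL}_N(S')$.

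By Kleiman's dimension estimate \cite{Kl}, applied on the faces of the special fibres, we can choose $g$ so that all the closed subsets $Z_i\cup f_i^{-1}(gD)$ are in good position. Our map then factors through $\Psi(G-gD)$. As the composite
$$G-gD\to\Omega^\infty\tilde K\xrightarrow{\ \theta\ }\Omega^\infty\tilde K_{(p)}$$
is null, $\theta$ kills the class.
\end{proof}

\subsection*{Vanishing in large weights}

\begin{prop}\label{prop:large}
Let $\sigma$ be a point of codimension $c$ of $S$, and $E$ a $j$-effective object of $\SHs(\kappa(\sigma))$. If $j+c\geq m+d$, then $\Phi(\sigma_*E)=0$.
\end{prop}

The supports which occur in the proof are not closed, and their closures may meet the faces badly. Two lemmas deal with this.

For a Laurent polynomial $f$ in $q$ variables and $w\in\ZZ^q$, let $\ini_wf$ be the sum of the terms of $f$ of lowest $w$-weight. For an integral $S'$-scheme $V$ of finite type with generic point above $\xi\in S'$, put
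$$\delta(V)=\dim\overline{\{\xi\}}+\trdeg\big(\kappa(V)/\kappa(\xi)\big)\,.$$

\begin{lm}\label{lm:tropical}
Let $B=\Spec\Lambda$ be of finite type over $S'$, and $V\subset B\times\Gm^q$ an integral closed subscheme, with ideal $\mathfrak a$. There is a finite set $\mathcal F\subset\mathfrak a$ such that, for all $w\in\ZZ^q$, the zero locus of $\ini_w\mathcal F$ in $B_0\times\Gm^q$ has dimension $\leq\delta(V)$.
\end{lm}

\begin{proof}
Suppose not. For each finite $\mathcal F$, the set of $w$ violating the bound is nonempty, and these sets form a filter base. Choose an ultrafilter containing them. On the character lattice $M$, declare $u\geq0$ if $\langle w,u\rangle\geq0$ for almost all $w$. This is a total preorder. Its kernel $M_0$ is saturated; let $e$ be the rank of $M/M_0$.

Each $f$ has an initial form $\ini f$ for this preorder, equal to $\ini_wf$ for almost all $w$. The ideal $J$ generated by the $\ini f$, for $f\in\mathfrak a$, is generated by finitely many of them. To reach a contradiction, it is thus enough to show that the special fibre of $\Spec\Lambda[M]/J$ has dimension $\leq\delta(V)$.

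The ideal $J$ is homogeneous for the grading by $M/M_0$. So $\Spec\Lambda[M]/J\simeq V'\times\Gm^e$, where $V'=\Spec\Lambda[M_0]/(J\cap\Lambda[M_0])$. Let $\Lambda'$ be the image of $\Lambda[M_{\geq0}]$ in $\kappa(V)$. Then $V'$ is the closed subscheme of $\Spec\Lambda'$ defined by the characters $u>0$. Let $z\in V'_0$, and choose a valuation ring of $\kappa(V)$ dominating $\Lambda'_z$. All characters $u>0$ have positive value, so the value group has rational rank $\geq e$. The valuation ring dominates the local scheme $\overline{\{\xi\}}$. Abhyankar's inequality now gives $e+\trdeg(\kappa(z)/k')\leq\delta(V)$, as required.
\end{proof}

\begin{num}
Let $\square^a=\AA^a$, with faces defined by equations $x_i=0$ or $x_i=1$. Let $C_*(\square^a,\partial)$ be the complex generated by the polynomial maps $\Delta^b\to\square^a$, modulo those which factor through a facet. The simplicial set of polynomial maps from $\Delta^\bullet$ to an affine space is contractible. So the homology of this complex is $\ZZ$, in degree $a$. The generator, or \emph{fundamental class}, is defined over any nonzero base ring. It is compatible with change of rings and, over $\RR$, with the topological fundamental class.
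\end{num}

\begin{lm}\label{lm:subdivision}
For each face $F$ of $\square^a$, including $\square^a$, let $D_F\subset(\AA^m\times F)^h$ be a closed subset of codimension $\geq m+d$. Let $D_F^\circ$ be its part above the interior of $F$, and $D=\bigcup_FD_F^\circ$. Then the fundamental class is represented by a combination of maps $f:\Delta^a\to\square^a$ such that $f^{-1}D$ lies in a closed subset of $A^a$ in good position.
\end{lm}

\begin{proof}
At each vertex of the cube, we use the coordinates $x_i$ or $1-x_i$ which vanish there, and call them again $x_i$. We match the vertices with the orthants of $\RR^a$, and identify each orthant with $\RR^a_{\geq0}$ by taking absolute values.

Fix a vertex, and a face $F=\{x_i=0,\ i\notin I\}$ through it. The subset $D_F$ comes from an affine \'etale neighbourhood $B$ of the special fibre of $\AA^m\times F$. There it is a union of integral subschemes $V$ with $\delta(V)\leq|I|$. Embed the part of $V$ where the $x_i$, $i\in I$, are invertible in $B\times\Gm^I$, as a graph. Lemma \ref{lm:tropical} provides a finite set $\mathcal F$ of Laurent polynomials. Do this for all vertices, faces and components.

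Choose a complete rational simplicial fan refining the orthants, with the following property. For each polynomial $\phi=\sum\phi_ux^u$ attached to a vertex, the function $w\mapsto\min_{\phi_u\neq0}\langle w,u\rangle$ is linear on each cone of the corresponding orthant. Let $z\in\square^a(S')$ be a point whose reduction lies in the interior. To a maximal cone $\tau$, with primitive generators $w_1,\dots,w_a$, attach the map
$$g_\tau:\square^a\to\square^a\,,\qquad x_i=z_i\prod_\nu y_\nu^{w_{\nu i}}\,,$$
written in the coordinates of the vertex corresponding to $\tau$.

Triangulate the source of each $g_\tau$ in the standard way, and add the results with the signs given by orientation. The facets $y_\nu=0$ are mapped into facets. The facets $y_\nu=1$ correspond to walls of the fan and cancel in pairs. We thus get a cycle of $C_a(\square^a,\partial)$. It is defined over $\ZZ[z]$, so its class can be computed over $\RR$, at the centre $z$ of the cube. There the sets $g_\tau((0,1]^a)$ tile $(0,1)^a$: in logarithmic coordinates, they are the cones of the fan. So our cycle represents the fundamental class.

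It remains to choose $z$. Fix $\tau$, and let $F$, $V$, $\mathcal F$ be as above. Suppose first that $F$ passes through the vertex of $\tau$. For $\phi\in\mathcal F$, put $e_\nu=\min_{\phi_u\neq0}\langle w_\nu,u\rangle$ and
$$\tilde\phi=\sum_u\phi_u\,z^u\prod_\nu y_\nu^{\langle w_\nu,u\rangle-e_\nu}\,.$$
This is a regular function on $(\AA^m\times g_\tau^{-1}F)^h$. The common zero locus $\tilde V$ of these functions is closed, and contains the preimage of the part of $V$ above the interior of $F$.

Let $(t,y)$ be a point of $\tilde V_0$, and put
$$J=\{\nu:y_\nu=0\}\,,\qquad w=\sum_{\nu\in J}w_\nu\,,\qquad z'_i=z_i\prod_{\nu\notin J}y_\nu^{w_{\nu i}}\quad(i\in I)\,.$$
By the linearity property, $\tilde\phi(t,y)$ is a nonzero multiple of $(\ini_w\phi)(z')$. So $(t,z')$ lies in the image in $\AA^m_{k'}\times\Gm^I$ of the zero locus of $\ini_w\mathcal F$. This image has dimension $\leq|I|$, hence codimension $\geq m$. For each fixed $y$, the pairs $(t,z)$ which can occur thus form a set of codimension $\geq m$.

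Now suppose that $F$ does not pass through the vertex of $\tau$. Then some of its equations are $x_i=1$. Use the polynomials $\mathcal F$ attached to the vertex of $F$ at which the free coordinates $x_i$, $i\in I$, vanish. We require from the start that the fan also have the linearity property for these polynomials on $\tau$; this is again finitely many conditions. The same computation then applies, since it involves only the coordinates indexed by $I$.

In all cases, over each face of each simplex of the triangulation, the triples $(t,y,z)$ which can occur lie in a constructible set of codimension $\geq m$. For $z$ with general reduction, the union of the sets $\tilde V$ is therefore in good position on every simplex.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
The functor $\Phi\sigma_*$ preserves colimits. We may therefore assume that $E$ is defined by the pointed sheaf $\mathcal X=(\PP^j/\PP^{j-1})\wedge V_+$, with $V$ smooth over $\kappa(\sigma)$. As $\Phi$ inverts $\AA^1$-equivalences of presheaves, we may replace $E$ by the Nisnevich sheafification $L_\nis\Sigma^\infty\mathcal X$. By the spectral sequence of a simplicial spectrum, it is enough to show that $\Phi(P)=0$ for each of the presheaves of abelian groups
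$$P(W)=\pi_i\big(L_\nis\Sigma^\infty\mathcal X\big)(W_\sigma)\,,\qquad W_\sigma=W\times_S\sigma\,.$$
For a rational point $v$ of $\AA^j=\PP^j-\PP^{j-1}$, define $\mathcal X_v$ and $P_v$ in the same way, with $\PP^j-v$ in place of $\PP^j$. Since $\PP^j-v$ is a line bundle over $\PP^{j-1}$, the presheaf $P_v$ is $\AA^1$-contractible. So $\Psi(P_v)=0$.

A class in $\pi_a\Phi(P)$ is represented by a section of $P$, on the complement of a thin subset of $A^a$, which vanishes on all facets. Pull it back along the map $\square^a\to\Delta^a$ with barycentric coordinates $x_1,(1-x_1)x_2,\dots,\prod(1-x_i)$. This map has degree $\pm1$ and sends facets into facets. We get $\alpha\in P(W)$, vanishing on all facets, where $W$ is the complement of a thin subset of $(\AA^m\times\square^a)^h$. Up to sign, our class is the image of the fundamental class under the chain map $f\mapsto f^*\alpha$.

Sections of Nisnevich sheaves of spectra commute with filtered colimits. Hence $\alpha$ comes from a pointed subsheaf $\mathcal Y$ of $\mathcal X$, on the small Nisnevich site of $W_\sigma$, generated by finitely many maps $U\to\PP^j\times V$ with $U$ \'etale over $W_\sigma$. Fix such a lift of $\alpha$. On each facet, it vanishes already in a finitely generated subsheaf containing the image of $\mathcal Y$.

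This gives finitely many maps to $\PP^j$. The field $\kappa(\sigma)$ is infinite. So we can choose $v$ such that the fibres of all these maps over $v$ have codimension $\geq j$ above every face. For each face $F$, let $D_F$ be the closure of the images of these fibres in $(\AA^m\times F)^h$. By flatness over $S$, it has codimension $\geq j+c\geq m+d$. Define $D$ as in Lemma \ref{lm:subdivision}.

If a map $f:W'\to W$ avoids $D$, the pullback of $\mathcal Y$ maps into $\mathcal X_v$. This gives a lift $\alpha_f\in P_v(W')$ of $f^*\alpha$, natural in $f$. For the same reason, $\alpha_f=0$ if $f$ factors through a facet. Apply this to the chain of Lemma \ref{lm:subdivision}, after removing closed subsets in good position. We see that the image of our class in $\pi_a\Psi(P)$ comes from $\pi_a\Psi(P_v)=0$. By Lemma \ref{lm:suslin}, the class is zero.
\end{proof}

\section{Comparison theorem: proof}\label{sec:proof}

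We now assume that $d+r\leq p$. All objects are localized at $p$. If an object $E$ carries an endomorphism $\psi$, we write $E\langle n\rangle$ for the cone of $\psi-\ell^n$.

\begin{lm}\label{lm:K}
If $k$ is infinite and $1\leq n\leq p-1$, then $Q_nK\langle n\rangle$ is negligible.
\end{lm}

\begin{proof}
The constant sheaf $\ZZ$ has no Nisnevich cohomology with nowhere dense support on a regular scheme. So $Q_nK\simeq Q_n\tilde K$, and Proposition \ref{prop:supports} gives a cofibre sequence
$$s^*Q_nK\langle n\rangle\to s^*\tilde K\langle n\rangle\to s^*\Phi_n\tilde K\langle n\rangle\,.$$

Formula \eqref{eq:stalk} holds for $K$ and for $\ZZ$, hence for $\tilde K$. For $1\leq j<n$, the integer $\ell^n-\ell^j$ is prime to $p$. By Proposition \ref{prop:upper}, the map $\psi-\ell^n$ is therefore invertible on $(s^*\Phi_n\tilde K)(k')$ for every $k'$. So the third term vanishes.

Zariski locally, $K$ is the spectrum associated with the commutative monoid $\coprod_eB\mathrm{GL}_e$. Pullback of motivic spaces preserves colimits and finite products. Hence $s^*K\simeq K_k$, and $s^*\tilde K\simeq\tilde K_k\simeq\Omega^\infty f_1\KGL$. By \ref{num:fields}, the middle term is $1$-effective.
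\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We may assume $d\geq1$. By Corollary \ref{cor:criterion}, we must show that $F_n$ is negligible for all $n\geq1$.

For $n>r$, this is Example \ref{ex:cycles}. For $n=1$, the sheaf $F_1$ is equivalent to the sheaf of units \cite[11.2.11]{CD1}. This is a smooth group scheme, so its Eilenberg--MacLane spectrum commutes with pullback, and $s^*F_1\simeq F_{1,k}$ is $1$-effective. We may thus assume
$$2\leq n\leq r\leq p-1\,.$$
In particular $k$ is imperfect, hence infinite.

Filter $\KGL_S$ by the codimension of supports in $S$. This filtration is finite and compatible with $\psi$. Its graded pieces are the sums of the objects $\sigma_*\sigma^!\KGL$, where $\sigma$ runs over the points of a given codimension $c$. The purity map
$$T^{-c}\wedge\sigma^*\KGL\to\sigma^!\KGL$$
is invertible by Quillen's d\'evissage \cite[13.6.3]{CD1}. It is natural in the spectrum \cite{DJK}, so it commutes with $\psi$.

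We filter its source by the objects $T^{-c}\wedge f_{j+c}\KGL$, for $j\geq0$. For $j=0$, this object has the same $\Omega^\infty$ as the whole spectrum. On the $i$-th slice of $\KGL$, the map $\psi$ is a scalar. For $i\geq0$ this scalar is $\ell^i$, as one sees on the $i$-th power of the Bott class. We stop the filtration when $j+c=n+p-1$.

Thus $K$, with its endomorphism $\psi$, is obtained by sums and finitely many extensions from the following objects, each of which occurs once:
\begin{itemize}
\item[(a)] $\sigma_*\ZZ(j)[2j]$, for $j\geq0$ and $j+c<n+p-1$, on which $\psi$ acts by $\ell^{j+c}$;
\item[(b)] $\sigma_*\Omega^\infty f_j\KGL$, for $j+c=n+p-1$.
\end{itemize}
We apply the functor $E\mapsto s^*Q_nE\langle n\rangle$ to each of them.

Let $E$ be of type (b). It has transfers, and
$$j+c\geq p+1\geq(r+1)+d\,.$$
By \ref{num:fields}, Proposition \ref{prop:large} and \eqref{eq:stalk}, we have $s^*\Phi_mE=0$ for $m=n$ and for $m=r+1$. Hence
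$$s^*Q_nE\simeq s^*E\simeq s^*Q_{r+1}E\,,$$
which is $1$-effective by Proposition \ref{prop:supports}(3).

Let $E$ be of type (a). If $j<n$, then $s^*Q_nE=0$ by Example \ref{ex:cycles}. If $n<j+c<n+p-1$, then $\ell^{j+c}-\ell^n$ is prime to $p$, so $E\langle n\rangle=0$. The only other case is $j=n$ and $\sigma=\eta$. There $\psi-\ell^n=0$, and Example \ref{ex:cycles} gives
$$s^*Q_nE\langle n\rangle\simeq s^*F_n[n]\oplus s^*F_n[n+1]\,.$$

In the quotient of $\SHs(k)$ by the $1$-effective objects, $s^*Q_nK\langle n\rangle$ is therefore isomorphic to $s^*F_n[n]\oplus s^*F_n[n+1]$. It is also zero there, by Lemma \ref{lm:K}. So $F_n$ is negligible.
\end{proof}

\begin{rem}\label{rem:limit}
The bound $d+r\leq p$ is used only in this section. Adams operations do not distinguish the weights $n$ and $n+p-1$ modulo $p$. The bound ensures that the second of these weights is large enough for Proposition \ref{prop:large} to dispose of it. For a ramified regular local ring with $p<d+r$ and $r\geq2$, this argument does not decide whether $\mu$ is invertible at $p$.
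\end{rem}

\end{document}
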